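\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\J}{\mathscr J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\DeclareMathOperator{\dv}{div}

\title{The vacuum boundary problem for the compressible Euler equations with unbounded entropy and no symmetry: global stability and the sharp Gevrey index}
\author{Claude}
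\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rickard proved that expanding affine solutions of the three-dimensional Euler equations with positive density and unbounded entropy are globally stable under spherically symmetric perturbations. We remove the symmetry assumption and determine the regularity needed to do so. We treat every $\gamma>1$ and densities that behave like the power $\alpha\ge0$ of the distance to the vacuum; positive density is the case $\alpha=0$. The affine solutions are globally stable under general small perturbations of Gevrey class $2$ with large enough radius. If $\alpha(\gamma-1)<1$, the index $2$ is optimal: generic data in $C^\infty$, or in a Gevrey space of any index $s>2$, have no classical solution on any time interval. If $\alpha(\gamma-1)\ge1$, stability holds with finitely many derivatives.
\end{abstract}

\section{Introduction}

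An ideal gas that fills a bounded moving domain $\Omega(t)\subset\mathbb R^3$ obeys
\begin{equation}\label{E:EULER}
\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla p=0,\qquad
\partial_t\rho+\dv(\rho\mathbf u)=0,\qquad
\partial_tS+\mathbf u\cdot\nabla S=0,\qquad p=\rho^\gamma e^S .
\end{equation}
Here $\mathbf u,\rho,S,p$ are the velocity, density, entropy and pressure, and $\gamma>1$. The gas is surrounded by a physical vacuum:
\begin{equation}\label{E:BC}
p=0,\qquad -\infty<\frac{\partial c_s^2}{\partial\mathbf n}<0,\qquad \mathcal V=\mathbf u\cdot\mathbf n\qquad\text{on }\partial\Omega(t),
\end{equation}
where $c_s^2=\gamma p/\rho$, $\mathbf n$ is the outer normal and $\mathcal V$ is the normal speed of the boundary.

We consider states in which $c_s^2$ is comparable to the distance to the boundary and $\rho$ to its power $\alpha\ge0$. Then $e^S$ is comparable to its power $1-\alpha(\gamma-1)$. So the entropy tends to $-\infty$ at the boundary if $\alpha(\gamma-1)<1$, is bounded if $\alpha(\gamma-1)=1$, and tends to $+\infty$ otherwise.

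Rickard \cite{R} studied the case $\alpha=0$ of positive density, and proved that the expanding affine solutions are globally stable under small spherically symmetric perturbations. He imposed the symmetry because of a loss of weight in the vorticity equation. We show that the obstruction is real, and that it can be overcome in Gevrey class $2$ and in no larger Gevrey class. Theorems \ref{T:MAIN} and \ref{T:ILL} give the following picture for perturbations without symmetry.
\begin{center}
\begin{tabular}{l|l|l}
perturbations & $\alpha(\gamma-1)<1$ (includes $\alpha=0$) & $\alpha(\gamma-1)\ge1$\\ \hline
Gevrey $s<2$, or $s=2$ with large radius & globally stable & globally stable\\
Gevrey $s=2$ with small radius & unstable & globally stable\\
Gevrey $s>2$, $C^\infty$, $C^K$ with $K$ large & generically no local solution & globally stable
\end{tabular}
\end{center}

We recall the closest earlier work. Local well-posedness in a physical vacuum is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM} for isentropic gases; see also Ifrim--Tataru \cite{IT}. Liu--Luo \cite{LL} treat variable bounded entropy. Affine motions were found by Ovsyannikov \cite{O}, Dyson \cite{D} and Sideris \cite{S}. Their global stability without symmetry was proved by Had\v zi\'c--Jang \cite{HJ} and Shkoller--Sideris \cite{SS} for constant entropy, and by Rickard--Had\v zi\'c--Jang \cite{RHJ} for bounded entropy, that is, for $\alpha(\gamma-1)=1$. Parmeshwar--Had\v zi\'c--Jang \cite{PHJ} obtained global isentropic flows of small density. We know of no earlier existence theorem for \eqref{E:EULER}--\eqref{E:BC} with unbounded entropy and general three-dimensional data, even for short time.

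The mechanism behind the dichotomy is convection, and at the linear level it is classical. Book \cite{B} found by separation of variables that self-similar gas balls with $\alpha(\gamma-1)<1$ have unstable modes of angular degree $\ell$, with growth rate of order $\sqrt\ell$. The same rate appears in Rayleigh--Taylor problems. For those, Ebin \cite{E} and Guo--Tice \cite{GT} proved ill-posedness, and Su \cite{Su} proved well-posedness in Gevrey class $2$ for two-dimensional water waves.

\subsection{Lagrangian Coordinates}

Let $B$ be the unit ball and $w(y)=1-|y|^2$. Let $\zeta(t,\cdot):B\to\Omega(t)$ be the flow map, $(D\zeta)_{ij}=\partial_j\zeta_i$ and $\J=\det D\zeta$. The mass and entropy equations say that $\rho\circ\zeta=\bar\rho\J^{-1}$ and $p\circ\zeta=\bar p\J^{-\gamma}$, with $\bar\rho,\bar p$ independent of time. We take
\[
\bar\rho=w^\alpha m,\qquad \bar p=w^{\alpha+1}q,\qquad m,q>0\ \text{on }\overline B .
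\]
The functions $m$ and $q$ need not be radial. Then \eqref{E:BC} holds as long as $\zeta$ is a regular diffeomorphism, and \eqref{E:EULER} becomes
\begin{equation}\label{E:LAG}
\zeta_{tt}=F[\zeta]:=-\bar\rho^{-1}\J(D\zeta)^{-\top}\nabla(\bar p\J^{-\gamma}),\qquad (\zeta,\zeta_t)|_{t=0}=(\zeta_0,\zeta_1).
\end{equation}
The coefficients are not singular, since
\begin{equation}\label{E:F}
F[\zeta]=m^{-1}\J(D\zeta)^{-\top}\big(2(\alpha+1)Py-w\nabla P\big),\qquad P:=q\J^{-\gamma}.
\end{equation}
A \emph{classical solution} on $[0,T]$ is a solution $\zeta\in C([0,T];C^3(\overline B))\cap C^2([0,T];C^1(\overline B))$ of \eqref{E:LAG} with $\J>0$ on $[0,T]\times\overline B$.

\subsection{Nonisentropic Affine Motion}

Given $\phi>0$ on $[0,1]$, put
\[
m_*(y)=\phi(|y|^2),\qquad q_*(y)=\frac12\int_0^1\sigma^\alpha\phi(1-\sigma w(y))\,d\sigma .
\]
For these profiles $\nabla\bar p=-\bar\rho y$. Hence $\zeta=A(t)y$ solves \eqref{E:LAG} if
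\begin{equation}\label{E:ODE}
A''=(\det A)^{1-\gamma}A^{-\top},\qquad \det A(0)>0 .
\end{equation}
As in \cite{RHJ}, we consider the set $\mathscr S$ of affine motions $(A,\phi)$ that expand in all directions:
\begin{equation}\label{E:EXP}
\det A(t)\ge c(1+t)^3\quad\text{for all } t\ge0\text{ and some }c>0.
\end{equation}
This is automatic for $\gamma\le5/3$ by \cite[Theorem 3]{S}. It is also automatic for every $\gamma>1$ if $A=a(t)I$, since $a$ is then convex and unbounded. The background solutions of \cite{R} have $\alpha=0$ and $A=a(t)I$.

\section{Formulation and Main Results}

\subsection{Perturbation of Affine Motion}

Set
\[
\tau=\log(1+t),\qquad X=\frac{\zeta}{1+t},\qquad \hat A=\frac{A}{1+t},\qquad \nu=\tfrac32(\gamma-1),\qquad \delta=\min(1,\nu).
\]
Since $F$ is homogeneous of degree $2-3\gamma$, equation \eqref{E:LAG} reads
\[
\TT X=F[X],\qquad \TT:=e^{2\nu\tau}(\partial_\tau^2+\partial_\tau).
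\]
Let $\TT^{-1}f$ be the solution of $\TT u=f$ with zero Cauchy data at $\tau=0$. We look for $X$ in the form
\begin{equation}\label{E:ANSATZ}
X=\hat Ay+u,\qquad u=e^{-\tau}(\zeta_0-A(0)y)+(1-e^{-\tau})(\zeta_1-A'(0)y)+\TT^{-1}f .
\end{equation}
The initial conditions then hold and $\TT u=f$. It remains to solve
\begin{equation}\label{E:PHI}
\Phi(f):=f+(\TT\hat A)y-F[X]=0 .
\end{equation}
Note that $(\TT\hat A)y$ is the value of $F[\hat Ay]$ for the profiles $m_*,q_*$.

\subsection{The $\theta$ Equation}

Let $\mathcal O_{ij}=y_i\partial_j-y_j\partial_i$. For a vector field $\theta$ define $(\mathcal O\theta)_i=\sum_j\mathcal O_{ij}\theta_j$ and
\begin{align}
\QQ\theta&:=\gamma w\dv\theta-2(\alpha+1)\,y\cdot\theta,\notag\\
\LL\theta&:=-w^{-\alpha}\nabla(w^\alpha\QQ\theta)-2(\alpha+1)\,y\,w^{-\alpha}\dv(w^\alpha\theta)\label{E:L1}\\
&\phantom{:}=-\gamma w^{-\alpha}\nabla(w^{\alpha+1}\dv\theta)-2(\alpha+1)(\mathcal O\theta-\theta).\label{E:L2}
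\end{align}
The two forms agree because the terms in $y(y\cdot\theta)/w$ cancel and $\nabla(y\cdot\theta)-y\dv\theta=\theta-\mathcal O\theta$. Every linearization of $F$ reduces to this one operator.

\begin{lemma}\label{L:NF}
Let $X\in C^3(\overline B)$ with $\J=\det DX>0$, and let $m\in C^1(\overline B)$, $q\in C^2(\overline B)$. Put
\[
M=q^{-1/\gamma}DX,\qquad \sH=m^{-1}q\J^{1-\gamma}(DX^\top DX)^{-1}.
\]
Then for $\theta\in C^2(\overline B)$ the linearization $F'[X]$ satisfies
\begin{equation}\label{E:NF}
F'[X](M\theta)=M\big(-\sH\LL\theta+\sB\,w\dv\theta+\sC\theta\big).
\end{equation}
The vector $\sB$ and the matrix $\sC$ are polynomials in $y$, $(DX)^{-1}$, $DX$, $D^2X$, $D^3X$, $Dm$, $Dq$, $D^2q$ and real powers of $\J,m,q$.
\end{lemma}

\begin{proof}
We work near a point of the open ball. For a local diffeomorphism $\varphi$, replacing $(X,\bar\rho,\bar p)$ by $(X\circ\varphi,\ (\bar\rho\circ\varphi)\det D\varphi,\ (\bar p\circ\varphi)(\det D\varphi)^\gamma)$ replaces $F$ by $F\circ\varphi$. Differentiate this identity along $\varphi=\mathrm{id}+sv$ at $s=0$:
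\[
F'[X](DXv)=v\cdot\nabla F+\frac{\dv(\bar\rho v)}{\bar\rho}F+\bar\rho^{-1}\J(DX)^{-\top}\nabla\Big(\J^{-\gamma}(v\cdot\nabla\bar p+\gamma\bar p\dv v)\Big).
\]
Take $v=q^{-1/\gamma}\theta$ and let $\chi=q^{-1/\gamma}P$. Then
\[
\J^{-\gamma}(v\cdot\nabla\bar p+\gamma\bar p\dv v)=\chi w^\alpha\QQ\theta,\qquad
\frac{\dv(\bar\rho v)}{\bar\rho}=q^{-1/\gamma}w^{-\alpha}\dv(w^\alpha\theta)+m^{-1}\theta\cdot\nabla(mq^{-1/\gamma}).
\]
Insert \eqref{E:F} and use \eqref{E:L1}. Up to terms that contain $\theta$ undifferentiated and have coefficients of the stated form, $F'[X](M\theta)$ equals
\[
m^{-1}\J(DX)^{-\top}\Big(-\chi\LL\theta+\nabla\chi\,\QQ\theta-q^{-1/\gamma}\nabla P\,(w\dv\theta-2\alpha\,y\cdot\theta)\Big).
\]
Since $m^{-1}\J\chi(DX)^{-\top}=M\sH$, this is \eqref{E:NF}.
\end{proof}

With $\xi=\TT^{-1}h=M\theta$, the linearized equation $\Phi'(f)h=g$ is $\TT\xi-F'[X]\xi=g$. By \eqref{E:NF} it becomes
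\begin{equation}\label{E:THETA}
\theta_{\tau\tau}+\theta_\tau+e^{-2\nu\tau}\sH\LL\theta=\mathsf f:=e^{-\delta\tau}\sB_0\theta_\tau+e^{-2\nu\tau}\big(\sB\,w\dv\theta+\sC_0\theta+M^{-1}g\big)
\end{equation}
with zero Cauchy data, where $\sB_0=-2e^{\delta\tau}M^{-1}M_\tau$ and $\sC_0=\sC-M^{-1}\TT M$.

\subsection{Notation}

For $s\ge1$ and $R>0$, the Gevrey space $G^s_R$ of index $s$ and radius $R$ has the norm
\[
\|u\|_{G^s_R}=\sup_\beta\frac{R^{|\beta|}}{(|\beta|!)^s}\|\partial^\beta u\|_{L^\infty(B)} .
\]
If $s<2$, then $G^s_R$ embeds in $G^2_{R'}$ for all $R,R'$.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2=L^2(B,w^\alpha dy)$. For $n\ge1$, let $\Pi_n$ be the orthogonal projection onto the polynomials of degree $\le n-1$ that are orthogonal to all polynomials of degree $<n-1$. It acts on vectors and matrices entry by entry. Put
\[
u_n=\Pi_nu,\qquad \NN=\sum_nn\,\Pi_n,\qquad \PP_\Theta=\sum_{n\le\Theta}\Pi_n .
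\]
A symmetric or antisymmetric operator that maps polynomials to polynomials without raising the degree commutes with every $\Pi_n$. This applies to $\mathcal O_{ij}$ and to the classical operator (see \cite{DX})
\[
\mathcal D=-w^{-\alpha}\dv(w^{\alpha+1}\nabla\,\cdot\,)-\sum_{i<j}\mathcal O_{ij}^2=-\Delta+(y\cdot\nabla)^2+(2\alpha+3)\,y\cdot\nabla .
\]
Looking at the terms of top degree, we see that $\mathcal D\Pi_n=(n-1)(n+2\alpha+2)\Pi_n$. Therefore
\begin{equation}\label{E:BERN}
\|w^{1/2}\nabla u_n\|^2+\sum_{i<j}\|\mathcal O_{ij}u_n\|^2\le(2\alpha+3)n^2\|u_n\|^2 .
\end{equation}

\subsection{High-order Norm}

For $k,\lambda\ge0$ let
\[
\mu=\NN^ke^{\lambda\NN^{1/2}},\qquad \|u\|_{k,\lambda}=\|\mu u\|,\qquad \kappa=\lceil\alpha\rceil+7 .
\]
The appendices show that these norms define algebras for $k\ge\kappa$, and that a derivative $\partial_j$ costs at most $\kappa$ units of $k$. Given a bounded nonincreasing function $\lambda(\tau)\ge0$, define
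\[
\tn{f}_k=\sup_{\tau\ge0}\|f(\tau)\|_{k,\lambda(\tau)}\qquad\text{for }f\in C([0,\infty);L^2).
\]
The functions with $\tn f_k<\infty$ form a Banach space. By interpolation they are continuous in $\tau$ for the norms $\|\cdot\|_{k',0}$ with $k'<k$.

\subsection{Main Theorems}

We call data \emph{spherically symmetric} if $m,q$ are radial and $\zeta_0,\zeta_1$ are radial functions times $y$.

\begin{theorem}[Global stability]\label{T:MAIN}
Let $\gamma>1$, $\alpha\ge0$ and $N\ge3$. There is an integer $K=K(N,\alpha)$ with the following property. Let $(A,\phi)\in\mathscr S$, and suppose that we are in one of three cases.
\begin{enumerate}[(a)]
\item $\phi$ is of some Gevrey class $s<2$ on $[0,1]$, for example analytic, and $\mathcal Z=G^2_{R_*}$. Here $R_*$ is a large constant depending only on $\gamma,\alpha,A,\phi$.
\item $\alpha(\gamma-1)\ge1$, $\phi\in C^K[0,1]$ and $\mathcal Z=C^K(\overline B)$.
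\item $A=a(t)I$, $\phi\in C^K[0,1]$, $\mathcal Z=C^K(\overline B)$, and the data are spherically symmetric.
\end{enumerate}
Then there are $\epsilon_0,C>0$ such that, whenever
\[
\epsilon:=\|\zeta_0-A(0)y\|_{\mathcal Z}+\|\zeta_1-A'(0)y\|_{\mathcal Z}+\|m-m_*\|_{\mathcal Z}+\|q-q_*\|_{\mathcal Z}\le\epsilon_0,
\]
problem \eqref{E:LAG} has a unique classical solution on $[0,\infty)$. Each $\zeta(t,\cdot)$ is a diffeomorphism onto its image, and for all $t\ge0$
\begin{equation}\label{E:MAIN}
\frac{\|\zeta-Ay\|_{C^N}}{1+t}+\|\zeta_t-A'y\|_{C^N}+(1+t)^{3\gamma-2}\|\zeta_{tt}-A''y\|_{C^N}\le C\epsilon .
\end{equation}
\end{theorem}

In cases (a) and (b) no symmetry is assumed, and the initial domain, velocity, density and entropy are perturbed independently. By \eqref{E:MAIN}, $\zeta_t$ converges in $C^N$ at the rate $(1+t)^{3-3\gamma}$. The next theorem shows that the hypotheses on $\mathcal Z$ are needed.

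\begin{theorem}[Ill-posedness]\label{T:ILL}
Let $\gamma>1$, $\alpha\ge0$ and $\alpha(\gamma-1)<1$.
\begin{enumerate}[(i)]
\item Fix positive $m,q\in C^2(\overline B)$. Let $\mathcal Z$ be $C^K(\overline B)$ with $K\ge3$, or $C^\infty(\overline B)$, or the closure of the polynomials in $G^s_R$ with $s>2$ and $R>0$. The pairs $(\zeta_0,\zeta_1)$ for which \eqref{E:LAG} has a classical solution on some interval $[0,T]$, $T>0$, form a meagre subset of $\mathcal Z\times\mathcal Z$.
\item Let $(A,\phi)\in\mathscr S$ with $\phi\in C^2[0,1]$, and $(m,q)=(m_*,q_*)$. There are $R_\sharp,c_\sharp>0$ and polynomial data that converge to $(A(0)y,A'(0)y)$ in $G^2_{R_\sharp}$, none of which has a classical solution on $[0,1]$ with $\|\zeta-Ay\|_{C^3}+\|\zeta_t-A'y\|_{C^1}\le c_\sharp$ for all $t\in[0,1]$.
\end{enumerate}
\end{theorem}

By (i) and Baire's theorem, every positive density affine solution of \cite{R} has arbitrarily small smooth perturbations with no classical solution at all.

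\begin{remark}
Our proof loses derivatives, so $K$ is much larger than $N$. Case (c) extends the theorem of \cite{R} to all $\alpha$ and to perturbed profiles, but for $\alpha=0$ it asks for more derivatives than \cite{R} does. Likewise, at $\alpha(\gamma-1)=1$, stability with fewer derivatives is the result of \cite{RHJ}. We do not determine the critical radius between $R_\sharp$ and $R_*$.
\end{remark}

The proofs rest on two facts. The linearization has the normal form \eqref{E:NF}, and $\LL$ commutes with $\NN$ and is bounded below by $-C\NN$. So high-order estimates can be made with functions of $\NN$, and no vorticity equation is needed. A component of degree $n$ grows at a rate $O(\sqrt n)$, and the expansion makes this rate integrable in $\tau$. Thus a finite loss of Gevrey radius suffices for all time.

The other tools are adapted from the literature. Time weights of our type are used in \cite{HJ,SS}, and Gevrey multipliers with a time-dependent radius in \cite{FT}. The iteration is that of Nash and Moser \cite{Mo}, which Makino \cite{Ma} applied to spherically symmetric vacuum problems. Identity \eqref{E:SCHW} is a form of Schwarzschild's criterion; compare \cite{Le}. Section \ref{S:ILL} uses convexity in the manner of Agmon--Nirenberg \cite{AN}.

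Section \ref{S:ENERGY} contains the energy estimates, Section \ref{S:PROOF} the existence proof, and Section \ref{S:ILL} the proofs of uniqueness and of Theorem \ref{T:ILL}.

\section{Energy Estimates}\label{S:ENERGY}

\subsection{Coercivity}

\begin{lemma}\label{L:L}
The operator $\LL$ is symmetric on $C^2(\overline B)$ and commutes with every $\Pi_n$. For $\theta\in C^2(\overline B)$,
\begin{equation}\label{E:WMULT}
\langle\LL\theta,w\theta\rangle\ge\|w\dv\theta\|^2-C\|\theta\|^2 .
\end{equation}
If $\alpha>0$, or if $y\cdot\theta=0$ on $\partial B$, then
\begin{equation}\label{E:SCHW}
\langle\LL\theta,\theta\rangle=\frac1\gamma\int_Bw^{\alpha-1}\Big((\QQ\theta)^2+4(\alpha+1)\big(\alpha(\gamma-1)-1\big)(y\cdot\theta)^2\Big)dy .
\end{equation}
\end{lemma}

\begin{proof}
The first term of \eqref{E:L2} is symmetric. So is $\mathcal O$, because $\mathcal O_{ij}^*=-\mathcal O_{ij}=\mathcal O_{ji}$. Neither raises degrees, which proves the first assertion. Let $z=y\cdot\theta$. Integration by parts in \eqref{E:L1} gives
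\[
\langle\LL\theta,w\theta\rangle=\int_Bw^\alpha\Big(\QQ\theta\,(w\dv\theta-2z)-2(\alpha+1)z\,(w\dv\theta-2\alpha z)\Big)dy .
\]
The leading term is $\gamma\|w\dv\theta\|^2$ with $\gamma>1$, so Young's inequality gives \eqref{E:WMULT}. If $w^\alpha z=0$ on $\partial B$, we obtain in the same way
\[
\langle\LL\theta,\theta\rangle=\int_Bw^{\alpha-1}\Big(\gamma(w\dv\theta)^2-4(\alpha+1)z\,w\dv\theta+4\alpha(\alpha+1)z^2\Big)dy .
\]
Completing the square gives \eqref{E:SCHW}.
\end{proof}

We treat the three cases of Theorem \ref{T:MAIN} together by setting
\begin{equation}\label{E:LAMBDA}
\iota=1,\quad\lambda(\tau)=\exp\Big(\frac\omega\delta e^{-\delta\tau}\Big)\quad\text{in case (a)};\qquad\quad \iota=0,\quad\lambda\equiv0\quad\text{in cases (b), (c)}.
\end{equation}
The constant $\omega>0$ is chosen in the proof of Proposition \ref{P:LIN}. In case (a) we have $\lambda\ge1$, and in all cases $\lambda'=-\omega e^{-\delta\tau}\lambda$. In case (c) every vector field in this section and the next is a radial function times $y$. This class consists of the fields that commute with $O(3)$, so all our operations preserve it.

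We write $C_*$ for constants that depend only on $\gamma,\alpha,A,\phi$. Constants $C$ may also depend on $N$, $k$ and $\omega$.

\begin{lemma}\label{L:K}
There is $c_0=c_0(\alpha,\gamma)$ such that $\KK=\LL+c_0\NN^\iota$ is positive and, for polynomial fields $\theta$ and all $k\ge0$,
\begin{gather}
\|\NN^{\iota/2}\theta\|_{k,\lambda}\le C_*\|\KK^{1/2}\theta\|_{k,\lambda},\qquad
\|\LL\theta\|_{k,\lambda}\le C_*\|\KK^{1/2}\theta\|_{k+1,\lambda},\label{E:K1}\\
\|w\dv\theta\|_{k,\lambda}\le C\|\KK^{1/2}\theta\|_{k,\lambda}.\label{E:K2}
\end{gather}
\end{lemma}

\begin{proof}
We claim that for large $c_0$ and $\theta=\theta_n$,
\[
n^\iota\|\theta\|^2+\|w\dv\theta\|^2\le C_*\langle\KK\theta,\theta\rangle,\qquad \langle\KK\theta,\theta\rangle\le C_*n^2\|\theta\|^2 .
\]
By \eqref{E:L2}, $\langle\LL\theta,\theta\rangle=\gamma\|w^{1/2}\dv\theta\|^2-2(\alpha+1)\langle\mathcal O\theta-\theta,\theta\rangle$. Together with \eqref{E:BERN}, this gives the upper bound in all cases and the lower bound in case (a). In case (c) we use $\mathcal O\theta=2\theta$ instead. In case (b) we have $\alpha>0$, and \eqref{E:SCHW} gives $\gamma\langle\LL\theta,\theta\rangle\ge\|\QQ\theta\|^2$. This proves the claim.

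Since $\KK$ commutes with $\Pi_n$, \eqref{E:K1} follows. The operator $w\dv$ and its adjoint $-w^{-\alpha}\nabla(w^{\alpha+1}\,\cdot\,)$ raise degrees by at most one. Hence $\Pi_j(w\dv\theta_n)=0$ for $|j-n|>1$, and \eqref{E:K2} follows too.
\end{proof}

\subsection{Estimates of the Coefficients}

Fix the indices
\[
d=3\kappa,\qquad k_0=2N+2d,\qquad k_1=k_0+20d,\qquad K\ge k_1+d\ \text{ even}.
\]
In case (a), take $R_*$ so large that $\lambda(0)<c_\alpha\sqrt{R_*}$, with $c_\alpha$ as in Lemma \ref{L:EMB}. The real powers of $m_*$ and $q_*$ are of Gevrey class $s<2$, so they lie in $G^2_{R_*}$. In all cases, Lemma \ref{L:EMB} now shows that these powers have finite norm $\|\cdot\|_{K,\lambda(0)}$, and that the perturbation of the data is $O(\epsilon)$ in this norm. Let $X$ be given by \eqref{E:ANSATZ}. Lemma \ref{L:TIME} gives
\begin{equation}\label{E:U}
\tn u_k+\tn{e^{\delta\tau}u_\tau}_k\le C(\epsilon+\tn f_k),\qquad k\le K.
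\end{equation}

\noindent\textbf{A priori assumption.} For a small $\epsilon_1>0$, which may depend on $N$ and $\omega$, we assume
\begin{equation}\label{E:APRIORI}
\epsilon+\tn f_{k_0+d}\le\epsilon_1 .
\end{equation}

\begin{lemma}\label{L:COEF}
Assume \eqref{E:APRIORI}, let $\kappa\le k\le K-d$, and put $\Gamma_k=1+\tn f_{k+d}$. Each of $M^{\pm1}$, $\sH$, $e^{\delta\tau}\sH_\tau$, $\sB$, $\sB_0$, $\sC_0$ has $\tn\cdot_k\le C\Gamma_k$. Moreover
\begin{gather}
C_*^{-1}I\le\sH\le C_*I,\qquad \|\sH(\tau)\|_{\kappa,0}\le C_*,\label{E:H}\\
\tn{\Phi(f)}_k\le C(\epsilon+\tn f_{k+d}),\qquad \tn{F'[X]\xi}_k\le C\big(\tn\xi_{k+2\kappa}+\Gamma_k\tn\xi_{3\kappa}\big).\label{E:TAME}
\end{gather}
If $\tn h_{k_0+d}\le\epsilon_1$, then
\begin{equation}\label{E:QUAD}
\tn{\Phi(f+h)-\Phi(f)-\Phi'(f)h}_{k_0}\le C\tn h_{k_0+d}^2 .
\end{equation}
Finally, $\tn{\Phi'(f)h}_{k_0}\le C\tn h_{k_0+d}$ for all $h$.
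\end{lemma}

\begin{proof}
Iterating \eqref{E:PROD} gives $\tn{v_1\cdots v_j}_k\le C^j\sum_i\tn{v_i}_k\prod_{l\ne i}\tn{v_l}_\kappa$. So if $\Psi$ is analytic near $0$ and $\tn v_\kappa$ is small, its power series gives $\tn{\Psi(v)-\Psi(0)}_k\le C\tn v_k$. We apply this to the inverse of $DX=\hat A(I+\hat A^{-1}Du)$, and to the real powers of $\J$, $m=m_*(1+(m-m_*)/m_*)$ and $q=q_*(1+(q-q_*)/q_*)$.

All the quantities in the statement are polynomials in these functions and those listed in Lemma \ref{L:NF}, together with $e^{\delta\tau}DX_\tau$ and $D\TT X=\TT\hat A+Df$. At most three derivatives of $u$ occur in the coefficients, and at most two in $F$. Each derivative costs $\kappa$ by Lemma \ref{L:EMB}. So \eqref{E:PROD}, \eqref{E:U} and Lemma \ref{L:TIME} give the bounds on the coefficients and \eqref{E:TAME}.

They also show that $\sH$ differs from its value at the affine motion by $O(\epsilon_1)$ in $\tn\cdot_\kappa$, which gives \eqref{E:H}. Finally, the same series show that $\Phi$ is a bounded analytic map from a small ball for $\tn\cdot_{k_0+d}$ into the space with norm $\tn\cdot_{k_0}$. This gives the last two assertions.
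\end{proof}

\subsection{Energy Identity}

We solve \eqref{E:THETA} by Galerkin's method. Let $\PP=\PP_\Theta$, and let $\theta(\tau)$ in the range of $\PP$ solve the linear ordinary differential equation
\begin{equation}\label{E:GAL}
\theta_{\tau\tau}+\theta_\tau+e^{-2\nu\tau}\PP\sH\LL\theta=\PP\mathsf f,\qquad\theta(0)=\theta_\tau(0)=0 .
\end{equation}
Let $\sG$ be the inverse of $\PP\sH$ on the range of $\PP$. It is symmetric, and
\[
\sG_\tau=-\sG\PP\sH_\tau\sG,\qquad [\NN^{1/4},\sG]=\sG\PP[\sH,\NN^{1/4}]\sG .
\]
By Lemma \ref{L:COEF} and \eqref{E:COMM0}, the following bounds hold on $L^2$, uniformly in $\Theta$:
\begin{equation}\label{E:G}
C_*^{-1}\le\sG\le C_*,\qquad\|\sG_\tau\|\le Ce^{-\delta\tau},\qquad\|[\NN^{1/4},\sG]\|\le C_* .
\end{equation}
Put $U=\mu\theta$ and $V=\mu\theta_\tau$, where $\mu=\NN^ke^{\lambda(\tau)\NN^{1/2}}$. Then $U_\tau=V+\lambda'\NN^{1/2}U$ and
\[
V_\tau+V+e^{-2\nu\tau}\PP\sH\KK U=\lambda'\NN^{1/2}V+e^{-2\nu\tau}\PP\big(c_0\sH\NN^\iota U-[\mu,\sH]\LL\theta\big)+\PP\mu\mathsf f .
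\]
Define
\begin{align*}
\EE_k&=e^{2\delta\tau}\big(\langle\sG V,V\rangle+e^{-2\nu\tau}\|\KK^{1/2}U\|^2\big)+\|U\|^2,\\
\mathscr D_k&=e^{2\delta\tau}\big(\|\NN^{1/4}V\|^2+e^{-2\nu\tau}\|\NN^{1/4}\KK^{1/2}U\|^2\big).
\end{align*}
Pair the equation for $V$ with $e^{2\delta\tau}\sG V$. We obtain
\begin{equation}\label{E:ID}
\tfrac12\EE_k'+e^{2\delta\tau}\big((1-\delta)\langle\sG V,V\rangle+(\nu-\delta)e^{-2\nu\tau}\|\KK^{1/2}U\|^2\big)-\lambda'\|\NN^{1/4}U\|^2=\sum_{j=0}^4Z_j,
\end{equation}
where
\begin{gather*}
Z_0=\lambda'e^{2\delta\tau}\big(\langle\NN^{1/2}V,\sG V\rangle+e^{-2\nu\tau}\|\NN^{1/4}\KK^{1/2}U\|^2\big),\qquad
Z_1=\tfrac12e^{2\delta\tau}\langle\sG_\tau V,V\rangle+\langle U,V\rangle,\\
Z_2=c_0e^{2(\delta-\nu)\tau}\langle\NN^\iota U,V\rangle,\qquad
Z_3=-e^{2(\delta-\nu)\tau}\langle[\mu,\sH]\LL\theta,\sG V\rangle,\qquad
Z_4=e^{2\delta\tau}\langle\mu\mathsf f,\sG V\rangle .
\end{gather*}
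The terms after $\frac12\EE_k'$ on the left of \eqref{E:ID} are nonnegative.

\subsection{Main Energy Inequality}

\begin{proposition}\label{P:LIN}
There is a choice of $\omega$, depending only on $\gamma,\alpha,A,\phi$, for which the following holds. Assume \eqref{E:APRIORI}, and let $\tn f_{k_1+d}$ and $\tn g_{k_1}$ be finite. Then $\Phi'(f)h=g$ has a solution $h$ such that
\begin{equation}\label{E:INV}
\tn h_{k-d}\le C\big(\tn g_k+\Gamma_k\tn g_{k_0}\big),\qquad k_0\le k\le k_1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\kappa+1\le k\le k_1$. We estimate the $Z_j$, using $\delta\le\nu$ and
\[
\|V\|\le C_*e^{-\delta\tau}\EE_k^{1/2},\qquad\|\KK^{1/2}U\|\le e^{(\nu-\delta)\tau}\EE_k^{1/2}.
\]

\underline{$j=0,1$}. Write $\langle\NN^{1/2}V,\sG V\rangle=\langle\NN^{1/4}V,\sG\NN^{1/4}V\rangle+\langle\NN^{1/4}V,[\NN^{1/4},\sG]V\rangle$. By \eqref{E:G} and Young's inequality,
\[
Z_0+Z_1\le-C_*^{-1}\omega\lambda e^{-\delta\tau}\mathscr D_k+Ce^{-\delta\tau}\EE_k .
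\]

\underline{$j=2$}. If $\iota=0$, then $Z_2\le Ce^{-\delta\tau}\EE_k$. If $\iota=1$, then \eqref{E:K1} gives
\[
|\langle\NN U,V\rangle|\le\|\NN^{3/4}U\|\,\|\NN^{1/4}V\|\le C_*\|\NN^{1/4}\KK^{1/2}U\|\,\|\NN^{1/4}V\| .
\]
Since $\lambda\ge1$ in this case, $Z_2\le C_*\lambda e^{-\delta\tau}\mathscr D_k$. This is the convective term.

\underline{$j=3$}. Apply \eqref{E:COMM} with $b=\sH$, $u=\LL\theta$ and $v=\sG V$. By \eqref{E:G} we have $\|\NN^{1/4}\sG V\|\le C_*\|\NN^{1/4}V\|$. By \eqref{E:K1},
\begin{gather*}
\|\LL\theta\|_{k-3/4,\lambda}\le C_*\|\NN^{1/4}\KK^{1/2}U\|,\\
\|\LL\theta\|_{k-1,\lambda}\le Ce^{(\nu-\delta)\tau}\EE_k^{1/2},\qquad
\|\LL\theta\|_{\kappa,\lambda}\le Ce^{(\nu-\delta)\tau}\EE_{\kappa+1}^{1/2}.
\end{gather*}
With Lemma \ref{L:COEF} this yields
\[
Z_3\le C_*\lambda e^{-\delta\tau}\mathscr D_k+Ce^{-\delta\tau}\big(\EE_k+\Gamma_k^2\EE_{\kappa+1}\big).
\]
The first constant does not depend on $\omega$, because it involves $\sH$ only through \eqref{E:H}.

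\underline{$j=4$}. By \eqref{E:PROD}, \eqref{E:K2} and Lemma \ref{L:COEF},
\[
e^{\delta\tau}\|\mathsf f\|_{k,\lambda}\le Ce^{-\delta\tau}\big(\EE_k^{1/2}+\Gamma_k\EE_{\kappa+1}^{1/2}+\tn g_k+\Gamma_k\tn g_\kappa\big),
\]
and $Z_4$ is at most $C\EE_k^{1/2}$ times this quantity.

Now choose $\omega$ so large that the terms in $\mathscr D_k$ have a nonpositive sum. Then
\[
\EE_k'\le Ce^{-\delta\tau}\big(\EE_k+\Gamma_k^2\EE_{\kappa+1}+\tn g_k^2+\Gamma_k^2\tn g_\kappa^2\big),\qquad\EE_k(0)=0 .
\]
Apply Gronwall's inequality first for $k=\kappa+1$, where $\Gamma_k\le2$, and then for general $k$. Uniformly in $\Theta$,
\begin{equation}\label{E:THETABOUND}
\tn\theta_k+\tn{e^{\delta\tau}\theta_\tau}_k\le C\big(\tn g_k+\Gamma_k\tn g_{\kappa+1}\big).
\end{equation}

By \eqref{E:GAL}, $\theta_{\tau\tau}$ is also uniformly bounded in $L^2$. Bounded sets for $\|\cdot\|_{3,0}$ are precompact for $\|\cdot\|_{2,0}$. So by the Arzel\`a--Ascoli theorem and interpolation, along some sequence $\Theta\to\infty$ both $\theta$ and $\theta_\tau$ converge in $\|\cdot\|_{2,0}$, locally uniformly in $\tau$. The limit solves \eqref{E:THETA}, and it satisfies \eqref{E:THETABOUND} by Fatou's lemma.

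By \eqref{E:PROD}, $\tn\xi_k$ obeys the same bound, where $\xi=M\theta$. Then $h=\TT\xi=g+F'[X]\xi$ solves $\Phi'(f)h=g$. By \eqref{E:TAME},
\[
\tn h_{k-d}\le\tn g_{k-d}+C\big(\tn\xi_{k-\kappa}+\Gamma_k\tn\xi_{3\kappa}\big).
\]
Since $\Gamma_{3\kappa}\le2$, this gives \eqref{E:INV}.
\end{proof}

\section{Proof of the Main Theorem}\label{S:PROOF}

We solve \eqref{E:PHI} by a Nash--Moser iteration. Let $\Theta_{j+1}=\Theta_j^{3/2}$ with $\Theta_0$ large, and let $f_0=0$. Given $f_j$ satisfying \eqref{E:APRIORI}, let $h_j$ be the solution of $\Phi'(f_j)h_j=-\Phi(f_j)$ from Proposition \ref{P:LIN}, and put
\[
f_{j+1}=f_j+\PP_{\Theta_j}h_j,\qquad e_j=\tn{\Phi(f_j)}_{k_0},\qquad U_j=\epsilon+\tn{f_j}_{k_1+d}.
\]
By \eqref{E:TAME} we have $\tn{\Phi(f_j)}_{k_1}\le CU_j$ and $e_j\le C\min(1,U_j)$. So \eqref{E:INV} gives
\[
\tn{h_j}_{k_0-d}\le Ce_j,\qquad\tn{h_j}_{k_1-d}\le CU_j .
\]
For $l\ge0$ the projections satisfy $\tn{\PP_\Theta h}_{k+l}\le\Theta^l\tn h_k$ and $\tn{(1-\PP_\Theta)h}_k\le\Theta^{-l}\tn h_{k+l}$. Hence
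\begin{equation}\label{E:NM1}
\tn{f_{j+1}-f_j}_{k_0+d}\le C\Theta_j^{2d}e_j,\qquad U_{j+1}\le C\Theta_j^{2d}U_j .
\end{equation}
Also $\Phi(f_{j+1})$ is the sum of $-\Phi'(f_j)(1-\PP_{\Theta_j})h_j$ and a Taylor remainder. If $\tn{f_{j+1}-f_j}_{k_0+d}\le\epsilon_1$, Lemma \ref{L:COEF} and $k_1-k_0=20d$ give
\begin{equation}\label{E:NM2}
e_{j+1}\le C\Theta_j^{-18d}U_j+C\Theta_j^{4d}e_j^2 .
\end{equation}
The constants $C$ here do not depend on $j$ or $\Theta_0$. We claim that
\begin{equation}\label{E:NM3}
e_j\le C_1\epsilon\,\Theta_j^{-8d},\qquad U_j\le C_1\epsilon\,\Theta_j^{5d}.
\end{equation}
First fix $\Theta_0$ with $\Theta_0^{d/2}\ge2C+2$. Then choose $C_1$ so that \eqref{E:NM3} holds for $j=0$, which is possible by \eqref{E:TAME}. Finally take $\epsilon_0$ small.

Suppose that \eqref{E:NM3} holds up to $j$. By \eqref{E:NM1},
\[
\sum_{i\le j}\tn{f_{i+1}-f_i}_{k_0+d}\le CC_1\epsilon\sum_i\Theta_i^{-6d}\le\epsilon_1-\epsilon,
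\]
so $f_{j+1}$ satisfies \eqref{E:APRIORI}. By \eqref{E:NM1} and \eqref{E:NM2},
\begin{gather*}
U_{j+1}\le CC_1\epsilon\,\Theta_j^{7d}\le C_1\epsilon\,\Theta_{j+1}^{5d},\\
e_{j+1}\le C_1\epsilon\,\Theta_j^{-12d}\big(C\Theta_j^{-d}+CC_1\epsilon\big)\le C_1\epsilon\,\Theta_{j+1}^{-8d}.
\end{gather*}
This proves the claim. Thus $f_j\to f$ in $\tn\cdot_{k_0+d}$, with $\Phi(f)=0$ and $\tn f_{k_0+d}\le C\epsilon$.

By \eqref{E:U} and Lemma \ref{L:EMB}, the functions $u$, $u_\tau$ and $f$ are continuous in time and $O(\epsilon)$ in $C^N(\overline B)$. For $\zeta=(1+t)X$ we have
\[
\zeta-Ay=(1+t)u,\qquad\zeta_t-A'y=u+u_\tau,\qquad\zeta_{tt}-A''y=(1+t)^{2-3\gamma}f .
\]
This gives \eqref{E:MAIN}. The map $A^{-1}\zeta=y+\hat A^{-1}u$ is $C^1$-close to the identity on the convex set $\overline B$, so it is a diffeomorphism onto its image. Uniqueness is part of Proposition \ref{P:TWO} below. \qed

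\section{Uniqueness and Ill-Posedness}\label{S:ILL}

In this section we use the time $t$, and $m,q\in C^2(\overline B)$ are any positive functions. A classical solution on $[0,T]$ is called \emph{$L$-bounded} if $\|\zeta\|_{C^3}+\|\zeta_t\|_{C^1}\le L$ and $\J\ge1/L$ on $[0,T]$. Every classical solution on $[0,T]$ is $L$-bounded for some $L$. Constants may depend on $T,L,m,q,\alpha,\gamma$.

\subsection{The Difference of Two Solutions}

\begin{proposition}\label{P:TWO}
Let $\gamma>1$ and $\alpha\ge0$. There are $\eta,\Lambda_0,C>0$ such that the following holds with $\psi(t)=(1-e^{-\eta t})/\eta$. Let $\zeta,\tilde\zeta$ be $L$-bounded solutions on $[0,T]$, and put $\xi=\tilde\zeta-\zeta$ and $\theta=q^{1/\gamma}(D\zeta)^{-1}\xi$. Then for all $\Lambda\ge\Lambda_0$,
\begin{equation}\label{E:TWO}
\frac1C\int_0^Te^{-2\Lambda\psi}\|\theta\|^2dt\le\langle\LL\theta(0),\theta(0)\rangle+C\Lambda^2\|\theta(0)\|^2+C\|\xi_t(0)\|^2+C\Lambda^2e^{-2\Lambda\psi(T)} .
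\end{equation}
In particular, a classical solution is determined by its data.
\end{proposition}

\begin{proof}
The expression \eqref{E:F} is affine in $D^2\zeta$ and smooth in $D\zeta$, and $D\zeta,D\tilde\zeta$ lie in a compact set of matrices with positive determinant. So
\[
\xi_{tt}=F'[\zeta]\xi+\mathcal R,\qquad|\mathcal R|\le C|D\xi|\,(|D\xi|+|D^2\xi|).
\]
Lemma \ref{L:INTERP} gives $\|\mathcal R\|\le C\|\xi\|$. Apply Lemma \ref{L:NF} with $X=\zeta$, and let $\sG$ now be the matrix $\sH^{-1}$. The quantities $M_t$, $M_{tt}=q^{-1/\gamma}D(F[\zeta])$ and $\sG_t$ are bounded. Hence
\[
\|\sG\theta_{tt}+\LL\theta\|\le C\big(\|\theta\|+\|\theta_t\|+\|w\dv\theta\|\big).
\]

Let $v=e^{-\Lambda\psi}\theta$ and $b=\Lambda\psi'=\Lambda e^{-\eta t}$. We take $\eta\ge1$ and $\Lambda_0=\eta e^{\eta T}$, so that $b\ge\eta$. Until $\eta$ is fixed, constants do not depend on it. Put
\[
I_0=\langle\sG v,v\rangle,\qquad I_1=\langle\sG v_t,v_t\rangle,\qquad W=\|w\dv v\|^2 .
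\]
Then
\begin{equation}\label{E:V}
\sG\big(v_{tt}+2bv_t+(b^2-\eta b)v\big)+\LL v=\mathsf r,\qquad\|\mathsf r\|^2\le C(I_1+b^2I_0+W).
\end{equation}
Since $\LL$ is symmetric and $v\in C([0,T];C^2)\cap C^2([0,T];L^2)$, difference quotients show that $\frac d{dt}\langle\LL v,v\rangle=2\langle\LL v,v_t\rangle$. Let $E=I_1+b^2I_0+\langle\LL v,v\rangle$. Pairing \eqref{E:V} with $2v_t$ gives
\begin{align*}
E'&=-4bI_1-2\eta b^2I_0+2\eta b\langle\sG v,v_t\rangle+2\langle\mathsf r,v_t\rangle+\langle\sG_tv_t,v_t\rangle+b^2\langle\sG_tv,v\rangle\\
&\le-(3b-\eta-C)I_1-(\eta-C)b^2I_0+C_2b^{-1}W .
\end{align*}

To control $W$, pair \eqref{E:V} with $wv$ and use \eqref{E:WMULT}. With $I_2=\langle\sG v_t,wv\rangle$ we get
\[
W\le-I_2'+C(I_1+b^2I_0)+CW^{1/2}I_0^{1/2},\qquad\text{so}\qquad W\le-2I_2'+C(I_1+b^2I_0).
\]
Also $|(b^{-1})'I_2|=\eta b^{-1}|I_2|\le I_0+I_1$. Therefore $\tilde E=E+2C_2b^{-1}I_2$ satisfies
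\[
\tilde E'\le-(3b-\eta-C)I_1-(\eta-C)b^2I_0 .
\]
Fix $\eta=C+1$. Then $\tilde E'\le-I_0$, and we integrate this over $[0,T]$. The bounds on the two solutions give $|\tilde E(T)|\le C\Lambda^2e^{-2\Lambda\psi(T)}$. Since $\|\theta_t(0)\|\le C(\|\xi_t(0)\|+\|\theta(0)\|)$, the value $\tilde E(0)$ is at most the sum of the first three terms on the right of \eqref{E:TWO}. This proves \eqref{E:TWO}.

If the data agree and $t_1<T$, then $\int_0^{t_1}\|\theta\|^2dt\le C\Lambda^2e^{-2\Lambda(\psi(T)-\psi(t_1))}$. Letting $\Lambda\to\infty$ gives $\theta=0$.
\end{proof}

\subsection{Convective Displacements}

For $\ell\ge2$ let $Y=\operatorname{Re}(y_1+iy_2)^\ell$ and $\sigma=(\alpha+1)/\gamma$, and define the polynomial field
\[
\vartheta_\ell=(\ell+1)w\nabla Y+2(\sigma+1)\big(\ell Yy-|y|^2\nabla Y\big).
\]

\begin{lemma}\label{L:TRIAL}
Let $\alpha(\gamma-1)<1$, and let $\chi\in C^2(\overline B)$ be positive. Then $\|\vartheta_\ell\|^2\simeq\ell^{1/2-\alpha}$, and there is $c>0$ such that
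\[
\langle\LL(\chi\vartheta_\ell),\chi\vartheta_\ell\rangle\le-c\,\ell\,\|\chi\vartheta_\ell\|^2\qquad\text{for all large }\ell .
\]
\end{lemma}

\begin{proof}
Since $Y$ is harmonic and homogeneous of degree $\ell$,
\[
y\cdot\vartheta_\ell=\ell(\ell+1)wY,\qquad\dv\vartheta_\ell=2\sigma\ell(\ell+1)Y,\qquad\text{so}\qquad\QQ\vartheta_\ell=0 .
\]
For fixed $\beta\ge0$, polar coordinates and the asymptotics of the Beta function give
\[
\int_Bw^\beta Y^2dy\simeq\ell^{-\beta-3/2},\qquad\int_Bw^\beta|\nabla Y|^2dy\simeq\ell^{1/2-\beta}.
\]
It follows that
\[
\|\vartheta_\ell\|^2\lesssim\ell^{1/2-\alpha}\simeq\|y\cdot\vartheta_\ell\|^2\le\|\vartheta_\ell\|^2,\qquad
\int_Bw^{\alpha-1}(y\cdot\vartheta_\ell)^2dy\simeq\ell^{3/2-\alpha}.
\]
The field $\chi\vartheta_\ell$ is tangent to $\partial B$, and $\QQ(\chi\vartheta_\ell)=\gamma w\,\nabla\chi\cdot\vartheta_\ell$. So in \eqref{E:SCHW} the first term is at most $C\|\vartheta_\ell\|^2$, and the second is at most $-c\ell\|\vartheta_\ell\|^2$.
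\end{proof}

\subsection{Proof of Theorem \ref{T:ILL}}

Let $\Sigma_{T,L}$ be the closure in $C^3\times C^1$ of the set of data of $L$-bounded solutions on $[0,T]$. The right side of \eqref{E:TWO} depends only on the two sets of data, and it is continuous for this topology. So it is nonnegative for any two elements of $\Sigma_{T,L}$.

Suppose that $(\zeta_0,\zeta_1)$ and $(\zeta_0+\varepsilon D\zeta_0\,\vartheta_\ell,\ \zeta_1)$ both belong to $\Sigma_{T,L}$. Then $\theta(0)=\varepsilon q^{1/\gamma}\vartheta_\ell$ and $\xi_t(0)=0$. Take $\Lambda=c'\sqrt\ell$ with $c'$ small. For large $\ell$, Lemma \ref{L:TRIAL} gives
\[
\varepsilon^2\ell^{3/2-\alpha}\le C\ell\,e^{-2c'\psi(T)\sqrt\ell}.
\]
Hence there is $c_1=c_1(T,L)>0$ such that, for all large $\ell$,
\begin{equation}\label{E:NOT}
(\zeta_0,\zeta_1)\in\Sigma_{T,L}\quad\Longrightarrow\quad\big(\zeta_0+e^{-c_1\sqrt\ell}D\zeta_0\,\vartheta_\ell,\ \zeta_1\big)\notin\Sigma_{T,L}.
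\end{equation}

Now let $\zeta_0$ be a fixed polynomial. Each component of $D\zeta_0\,\vartheta_\ell$ is a combination, with coefficients $O(\ell^2)$, of a bounded number of products of at most $\ell+C$ factors taken from $y_j$ and $y_1\pm iy_2$. Therefore $|\partial^\beta(D\zeta_0\,\vartheta_\ell)|\le C\ell^2(\ell+C)^{|\beta|}$ on $B$. Using $x^j/j!\le e^x$, we obtain
\begin{equation}\label{E:GEV}
\|D\zeta_0\,\vartheta_\ell\|_{G^s_R}\le C\ell^2\exp\big(s\,(R(\ell+C))^{1/s}\big).
\end{equation}
Thus $e^{-c_1\sqrt\ell}D\zeta_0\,\vartheta_\ell\to0$ in each space $\mathcal Z$ of part (i).

Polynomials are dense in $\mathcal Z$. So if the closed set $\Sigma_{T,L}\cap(\mathcal Z\times\mathcal Z)$ had an interior point, it would have a polynomial one, contradicting \eqref{E:NOT}. All data that admit a classical solution lie in $\bigcup_j\Sigma_{1/j,\,j}$. This proves (i).

For (ii), choose $c_\sharp$ and $L$ so that every solution on $[0,1]$ within distance $c_\sharp$ of the affine one is $L$-bounded. Apply \eqref{E:NOT} with $T=1$ and $(\zeta_0,\zeta_1)=(A(0)y,A'(0)y)$. By \eqref{E:GEV}, the perturbations tend to zero in $G^2_{R_\sharp}$ if $2\sqrt{R_\sharp}<c_1$. \qed

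\appendix

\section{Embeddings and Interpolation}

For $y\in\overline B$ and $0<r\le1$, let $B'(y,r)$ be the ball of radius $r/4$ centred at $(1-r/2)y$. It lies in $B\cap B_r(y)$. On it we have $w\ge c(w(y)+r)$, while $w\le C(w(y)+r)$ on all of $B\cap B_r(y)$.

\begin{lemma}\label{L:EMB}
For $k,\lambda\ge0$ and integers $j\ge0$,
\begin{gather}
\sum_nn^3e^{\lambda\sqrt n}\|u_n\|_\infty\le C(\alpha)\|u\|_{\kappa,\lambda},\label{E:WIENER}\\
\|\nabla u\|_{k,\lambda}\le C\|u\|_{k+\kappa,\lambda},\qquad\|u\|_{C^j}\le C\|u\|_{2j+\kappa,0},\qquad\|u\|_{2j,0}\le C\|u\|_{C^{2j}}.\notag
\end{gather}
There is $c_\alpha>0$ such that $\|u\|_{k,\lambda}\le C\|u\|_{G^2_R}$ whenever $\lambda<c_\alpha\sqrt R$.
\end{lemma}

\begin{proof}
Markov's inequality on the ball \cite{K} states that $\|\nabla P\|_\infty\le n^2\|P\|_\infty$ for polynomials $P$ of degree at most $n$. So $|P|\ge\frac12\|P\|_\infty$ on $B'(y,1/(2n^2))$, where $y$ is a maximum point of $|P|$. This gives $\|P\|_\infty\le Cn^{\alpha+3}\|P\|$. Apply both bounds to $u_n$, note that $\nabla u_n$ has lower degree than $u_n$, and sum with the Cauchy--Schwarz inequality. This proves the first three estimates. The fourth holds because $\|u\|_{2j,0}\le C\|(1+\mathcal D)^ju\|$.

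For the last one, let $\|u\|_{G^2_R}=1$ and let $l\ge R$ be an even integer. Then $\|\partial^\beta u\|_\infty\le(l^2/R)^{|\beta|}$ for $|\beta|\le l$. We have $\partial^\beta(y\cdot\nabla u)=y\cdot\nabla\partial^\beta u+|\beta|\partial^\beta u$. By induction, any product of $p$ of the fields $\partial_i$ and $y\cdot\nabla$ maps $u$ to a function $v$ with
\[
\|\partial^\beta v\|_\infty\le(4l^2/R)^p(l^2/R)^{|\beta|}\qquad\text{for }p+|\beta|\le l .
\]
Expanding $\mathcal D^{l/2}$ into such products gives, for $n\ge2$,
\[
\|u_n\|\le(n-1)^{-l}\|\mathcal D^{l/2}u\|\le C\Big(\frac{C_\alpha l^2}{Rn}\Big)^l .
\]
For large $n$, take the largest even $l\le(Rn/(eC_\alpha))^{1/2}$. Then $\|u_n\|\le Ce^{-c_\alpha\sqrt{Rn}}$, as required.
\end{proof}

The next lemma is a weighted version of a pointwise interpolation inequality; compare \cite{MS}.

\begin{lemma}\label{L:INTERP}
For $\xi\in C^3(\overline B)$ we have $\big\|\,|D\xi|\,(|D\xi|+|D^2\xi|)\big\|\le C\|\xi\|_{C^3}\|\xi\|$.
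\end{lemma}

\begin{proof}
Normalize $\|\xi\|_{C^3}=1$. Let $\mathcal M\le1$ be the centred maximal function of $|\xi|$ for the measure $\mathbf 1_Bw^\alpha dy$. The centred maximal operator of a Radon measure on $\mathbb R^3$ is bounded on $L^2$ of that measure \cite[Theorem 2.19]{Mat}, so $\|\mathcal M\|\le C\|\xi\|$.

By the properties of $B'(y,r)$, the unweighted mean of $|\xi|$ over this ball is at most $C\mathcal M(y)$. So the quadratic Taylor polynomial of $\xi$ at $y$ has mean modulus at most $C(\mathcal M(y)+r^3)$ there. All norms on quadratic polynomials are equivalent, so scaling gives
\[
r^j|D^j\xi(y)|\le C(\mathcal M(y)+r^3),\qquad j=1,2 .
\]
Choosing $r^3=\mathcal M(y)$ yields $|D\xi|\le C\mathcal M^{2/3}$ and $|D^2\xi|\le C\mathcal M^{1/3}$. Hence $|D\xi|(|D\xi|+|D^2\xi|)\le C\mathcal M$.
\end{proof}

\section{Products and Commutators}

\begin{lemma}
Let $k\ge0$ and $0\le\lambda\le\lambda_0$. With $C_0=C_0(\alpha)$ and $C=C(\alpha,k,\lambda_0)$,
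\begin{align}
\|bu\|_{k,\lambda}&\le C\big(\|b\|_{\kappa,\lambda}\|u\|_{k,\lambda}+\|b\|_{k,\lambda}\|u\|_{\kappa,\lambda}\big),\label{E:PROD}\\
\|[\NN^{1/4},b]u\|&\le C_0\|b\|_{\kappa,0}\|u\|,\label{E:COMM0}
\end{align}
and, if $k\ge1$,
\begin{equation}\label{E:COMM}
\begin{split}
|\langle[\mu,b]u,v\rangle|&\le C_0\lambda\|b\|_{\kappa,0}\|u\|_{k-3/4,\lambda}\|\NN^{1/4}v\|\\
&\quad+C\big(\|b\|_{\kappa,\lambda}\|u\|_{k-1,\lambda}+\|b\|_{k,\lambda}\|u\|_{\kappa,\lambda}\big)\|v\| .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By density we may assume that $b,u,v$ are polynomials. Let $\mu_n=n^ke^{\lambda\sqrt n}$. Then
\[
\langle\mu(bu),v\rangle=\sum_{i,j,n}\mu_n\langle b_iu_j,v_n\rangle,\qquad
\langle[\mu,b]u,v\rangle=\sum_{i,j,n}(\mu_n-\mu_j)\langle b_iu_j,v_n\rangle .
\]
By orthogonality, a term vanishes unless each of $i,j,n$ is smaller than the sum of the other two. We will use \eqref{E:WIENER} and the bound
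\begin{equation}\label{E:BAND}
\sum_{j,n:\,|n-j|<i}x_jz_n\le2i\,\|x\|_{\ell^2}\|z\|_{\ell^2}.
\end{equation}

\emph{Terms with $2i>j$.} Here $n<3i$ and $\sqrt n\le\sqrt i+\sqrt j$, so $\mu_n+\mu_j\le C\mu_ie^{\lambda\sqrt j}$. Use $|\langle b_iu_j,v_n\rangle|\le\|b_i\|\|u_j\|_\infty\|v_n\|$, and apply \eqref{E:BAND} to the sum over $|n-i|<j$. In both sums these terms contribute at most $C\|b\|_{k,\lambda}\|u\|_{\kappa,\lambda}\|v\|$.

\emph{Terms with $2i\le j$.} Here $j/2\le n\le3j/2$, and $\mu_n/\mu_j=e^x$ with
\[
|x|\le\frac{2ki}j+\frac{\lambda i}{\sqrt j}\le k+\lambda\sqrt i .
\]
Since $|e^x-1|\le|x|+x^2e^{|x|}$,
\[
\mu_n\le Ce^{\lambda\sqrt i}\mu_j,\qquad|\mu_n-\mu_j|\le\Big(2\lambda\,i\,j^{-3/4}n^{1/4}+C\,i^2e^{\lambda\sqrt i}j^{-1}\Big)\mu_j .
\]
Now use $|\langle b_iu_j,v_n\rangle|\le\|b_i\|_\infty\|u_j\|\|v_n\|$, then \eqref{E:BAND}, and sum in $i$ with \eqref{E:WIENER}. This gives the remaining terms of \eqref{E:PROD} and \eqref{E:COMM}.

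Finally, $|n^{1/4}-j^{1/4}|\le i$ whenever $|n-j|<i$. So the last argument, applied to all terms, gives \eqref{E:COMM0}.
\end{proof}

\section{Time Based Inequalities}

\begin{lemma}\label{L:TIME}
For $(A,\phi)\in\mathscr S$, the matrices $\hat A$, $\hat A^{-1}$, $e^{\delta\tau}\hat A_\tau$ and $\TT\hat A$ are bounded on $[0,\infty)$. If $u=\TT^{-1}f$, then $\tn u_k+\tn{e^{\delta\tau}u_\tau}_k\le C\tn f_k$.
\end{lemma}

\begin{proof}
If $\TT u=f$, then
\[
u_\tau(\tau)=e^{-\tau}u_\tau(0)+\int_0^\tau e^{-(\tau-s)}e^{-2\nu s}f(s)\,ds .
\]
Since $\delta\le1$ and $\delta<2\nu$, the kernel has integral at most $Ce^{-\delta\tau}$. As $\lambda$ is nonincreasing, this proves the second assertion.

Equation \eqref{E:ODE} conserves $\frac12|A'|^2+\frac1{\gamma-1}(\det A)^{1-\gamma}$, so $\hat A$ is bounded. By \eqref{E:EXP}, so are $\hat A^{-1}$ and $\TT\hat A=(\det\hat A)^{1-\gamma}\hat A^{-\top}$. The formula above then bounds $e^{\delta\tau}\hat A_\tau$.
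\end{proof}

\end{document}
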